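\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\met}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}

\title[Higher Regularity of the Singular Set]{Minimal Submanifolds with Cylindrical Tangent Cones: Higher Regularity of the Singular Set}
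\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a stationary integral varifold near a point with a multiplicity one tangent cone $\bC_0\times\R^k$, where $\bC_0$ has an isolated singularity and dimension at least two. If the points of maximal density contain a continuous graph over the axis, we prove that the singular set is a $C^\infty$ submanifold and that the tangent cones along it are unique. This holds in every codimension, without stability or integrability assumptions. For analytic metrics we prove that the singular set is real analytic if $\bC_0$ is integrable, or if the tangent cones are approached at a power rate. For this class of singularities this answers a question of Mazzeo and Parker.\\
The proof adapts the method of Koch, R\"uland and Shi for the thin obstacle problem: we straighten the singular set, work in spaces which encode the leading asymptotics at the resulting edge, and obtain tangential analyticity from analytic dependence on an artificial parameter.
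\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the regularity of the singular set of a minimal submanifold with an edge. Let $\met$ be a smooth Riemannian metric near the origin of $\R^d\times\R^k$, $k\geq1$, which is Euclidean at the origin. Let $V$ be an integral varifold of dimension $n=m+k$ which is stationary for $\met$, and let $\Theta_V$ be its density. We write $X=(x,y)$ and call $\{0\}\times\R^k$ the \emph{axis}. A \emph{regular cone} is a minimal cone $\bC_0\subset\R^d$ of dimension $m\geq2$, other than a plane, whose link $\Sigma=\bC_0\cap\mathbb S^{d-1}$ is a smooth, closed, embedded, possibly disconnected submanifold. We make two assumptions:
\begin{itemize}
\item[(H1)] For some regular cone $\bC_0$, the cylinder $\bC=\bC_0\times\R^k$ with multiplicity one is a tangent cone of $V$ at the origin.
\item[(H2)] There is a continuous map $g$ from a neighborhood of $0\in\R^k$ to $\R^d$ with $g(0)=0$ and $\Theta_V(g(y),y)\geq\Theta:=\Theta_V(0)$.
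\end{itemize}
Given (H1), condition (H2) holds whenever the density is constant along a $k$-dimensional $C^1$ submanifold through the origin. Indeed, its tangent plane consists of singular points of $\bC$, so it is the axis. Some condition of this kind is needed, since an isolated singularity can have a cylindrical tangent cone \cite{Sze21}.

Simon \cite{Sim93} showed that in the absence of gaps, and under an integrability hypothesis on the Jacobi fields of the cone, the singular set is a $C^{1,\alpha}$ submanifold. No equation is prescribed for this submanifold, and it is not clear whether it has to be more regular. Mazzeo and Parker \cite{MP26} recently constructed non-product examples, whose singular sets are analytic. They suggested a threshold phenomenon as in free boundary problems: in an analytic metric, a singular set which is a submanifold of sufficiently high finite regularity should automatically be analytic.

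\subsection{Main results and ideas}

Our first result shows that under (H1) and (H2) continuity is already above the threshold. Recall that $\bC_0$ is \emph{integrable} if every Jacobi field of $\Sigma\subset\mathbb S^{d-1}$ is the initial velocity of a family of minimal submanifolds of the sphere. Cones over minimal products of two spheres, such as the Simons cone, have this property \cite{AA81}.

\begin{thm}\label{thm:main}
Assume (H1) and (H2), and let $\Gamma$ be the graph of $g$.
\begin{itemize}
\item[(i)] Near the origin, $\sing V=\Gamma$ and $\Gamma$ is a $C^\infty$ submanifold. At each of its points $p$ the density is $\Theta$ and the tangent cone $\bC_p$ is unique. It is the product of a regular cone and $T_p\Gamma$, with multiplicity one.
\item[(ii)] If $\met$ is real analytic and $\bC_0$ is integrable, then $\Gamma$ is real analytic near the origin.
\end{itemize}
\end{thm}

Integrability is only used to produce a rate of convergence. Thus every edge of class $C^{1,\alpha}$ is analytic, whatever its cross section:

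\begin{thm}\label{thm:rate}
Assume (H1) and (H2), and let $\met$ be real analytic. Suppose that there are $K,\alpha>0$ such that
\begin{equation}\label{eq:rate}
\dist(X-p,\bC_p)\leq K|X-p|^{1+\alpha}
\end{equation}
for all $p\in\Gamma$ and $X\in\spt V$ near the origin. Then $\Gamma$ is real analytic near the origin.
\end{thm}

In the top stratum of an area minimizing hypersurface, both hypotheses can be dropped on a dense set.

\begin{cor}\label{cor:hyp}
Let $V$ be an area minimizing boundary in a smooth Riemannian manifold of dimension $n+1\geq9$, and let $S\subset\sing V$ be an $(n-7)$-dimensional $C^1$ submanifold. Then near each point of a dense, relatively open subset of $S$, the set $S$ is of class $C^\infty$ and coincides with $\sing V$.
\end{cor}

We do not decide whether $\Gamma$ is analytic when $\bC_0$ is non-integrable and \eqref{eq:rate} fails; there we only obtain smoothness. Cones with higher multiplicity or singular links are not treated.

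The proofs follow the strategy which Koch, R\"uland and Shi \cite{KRS} developed for the thin obstacle problem. They fix the free boundary by a change of variables and solve the transformed equation in spaces adapted to the asymptotics at the edge. Regularity is proved only in the tangential directions, by a parameter trick due to Angenent \cite{Ang90}. Restricting to these directions is essential for us too, as the Jacobi fields of $\bC_0$ may have irrational homogeneities. Three new difficulties arise.\\

\emph{Straightening the singular set.} There is no distinguished derivative of the solution which could serve as a coordinate. Instead, in each slice $\{y=\mathrm{const}\}$ and at each radius $r$, we select a center $G(r,y)$ by requiring orthogonality to the translational Jacobi fields of $\bC_0$. This yields a parametrization of $V$ over the fixed cylinder $\bC$, in which $g$ is the boundary value of $G$.\\

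\emph{Initial regularity.} At the outset we do not know that $V$ stays close to $\bC$ at small scales, so the parametrization exists only above a stopping scale. A linear estimate for differences in $y$ shows that the dependence on $y$ decays like a power, away from both ends of the range of scales. Each slice is then almost minimal with a summable error. The \L ojasiewicz--Simon inequality, applied slice by slice, shows that the stopping scale is zero.\\

\emph{Lack of surjectivity.} In general the linearized operator has an infinite dimensional cokernel in our spaces, so the implicit function theorem is not available. However, the operator is bounded below for \emph{every} regular cone. We show that this suffices for analytic dependence along a family of solutions which is already known to exist.

\subsection{Literature and related results}

For $k=0$ the tangent cone is unique by Allard and Almgren \cite{AA81} in the integrable case, and by Simon \cite{Sim83} in general. Without integrability the convergence may be logarithmic \cite{AS88}. For $k\geq1$ the closest earlier result is the $C^{1,\alpha}$ theorem of \cite{Sim93}. Its method has been extended to polyhedral cones \cite{CES22} and to special Lagrangians \cite{Ye26}. If gaps are allowed, the singular strata are rectifiable \cite{Sim95,NV20}, and in smooth metrics the singular set can be an arbitrary closed subset of the axis \cite{Sim23}.

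Analyticity of singular sets is known for junctions of minimal hypersurfaces, which correspond to $m=1$, by Kinderlehrer, Nirenberg and Spruck \cite{KNS78}. Partial Legendre transforms were applied to the Signorini problem in \cite{KPS15,KRS}, to branch sets of constant frequency by Krummel \cite{Kru14}, and to $\mathbb Z_2$-harmonic spinors by Li, Parise and Zhang \cite{LPZ26}.

We borrow several tools. The use of density pinching without gaps to propagate a cylindrical structure goes back to \cite{HL90,Sim93}. The Bessel function analysis of the model operator is standard in the edge calculus \cite{Maz91}, and the derivation of estimates from a Liouville theorem follows \cite{Sim97}. Lemma \ref{lem:loj} is a variant of the argument of \cite{Sim83}. Fixing a center by an orthogonality condition is the usual modulation device.

\subsection{Outline of the article}

Section \ref{sec:prelim} contains the normalizations and the notation. The transformation is constructed in Section \ref{sec:trafo}, and the linear estimates are proved in Section \ref{sec:spaces}. In Section \ref{sec:asymp} we show that the transformation extends up to the singular set. Section \ref{sec:reg} completes the proofs of the main results. Three auxiliary lemmas are proved in the Appendix, Section \ref{sec:append}.

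\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and normalizations}

We use the following standard facts on stationary integral varifolds \cite{All72,SimGMT,Sim93}. They also hold along smoothly converging metrics.
\begin{itemize}
\item[(V1)] The mass ratios in geodesic balls are monotone in the radius $s$ up to a factor $e^{Cs}$. Sequences of locally bounded mass subconverge to stationary integral varifolds, and the density is upper semicontinuous along them.
\item[(V2)] Where the limit is a smooth submanifold of multiplicity one, the convergence is smooth. A cone of density one is a plane; in particular $\Theta>1$.
\item[(V3)] In Euclidean space, a varifold with constant mass ratios about the origin is a cone. The points at which its density is at least that at the origin form a linear subspace, the \emph{spine}, along which it is translation invariant.
\end{itemize}
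For a normal field $v$ on $\Sigma$, let $\mathcal A(v)$ be the area of $\{(\sigma+v)/\sqrt{1+|v|^2}\}$, and let $\mathcal A'(v)$ be its $L^2$ gradient. By \cite[Theorem 3]{Sim83} there is $\vartheta\in(0,1/2]$ such that
\begin{equation}\label{eq:LS}
|\mathcal A(v)-\mathcal A(0)|^{1-\vartheta}\leq C\|\mathcal A'(v)\|_{L^2(\Sigma)}\quad\text{if $\|v\|_{C^3}$ is small.}
\end{equation}
If $\bC_0$ is integrable one can take $\vartheta=1/2$; see \cite[Lemma 1]{AS88} and \cite[Sections 3.13--3.14]{Sim96}.

Let $V_{p,s}$ be the image of $V$ under $X\mapsto(X-p)/s$. We fix $\lambda_i\to0$ such that $V_i:=V_{0,\lambda_i}\to\bC$, and put
\[
\met_i=\met(\lambda_i\,\cdot),\qquad g_i=\lambda_i^{-1}g(\lambda_i\,\cdot),\qquad p_i(y)=(g_i(y),y).
\]
Then the following holds:
\begin{itemize}
\item[(N1)] $g_i\to0$ locally uniformly.
\item[(N2)] If $y_i$ is bounded and $0<s_i\leq1$, then $(V_i)_{p_i(y_i),s_i}$ subconverges to a stationary cone of density $\Theta$.
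\end{itemize}
For (N1), note that the graph of $g_i$ over a ball is connected and passes through the origin. By (V2) it misses $\{\eps\leq|x|\leq1\}$ for large $i$. For (N2), the mass ratios of $V$ about $\lambda_ip_i(y_i)\to0$ at radii tending to zero are at least $\Theta-o(1)$ by (H2) and (V1). They are at most $\Theta+o(1)$ by monotonicity and comparison with small fixed balls about the origin. Now use (V3).

From now on $i$ is large, and we often write $g,p$ for $g_i,p_i$. Unless stated otherwise, constants $C$ are independent of $i$ and of the parameter $\delta_0$ below. We denote by $\eps_i$ a null sequence and by $\alpha\in(0,1)$ an exponent independent of $i$. Both may change from line to line.

\subsection{Notation}\label{sec:notation}

\emph{Geometry.}
\begin{itemize}
\item $\bC^*=(\bC_0\setminus\{0\})\times\R^k$, and $x=r\sigma$ with $\sigma\in\Sigma$.
\item $P=P(\sigma)$ is the orthogonal projection onto the tangent space of $\bC^*$, and $e^\perp=(I-P)e$. The covariant derivative $\nabla$ of $\bC^*$ acts componentwise on vector valued maps. Tensors are regarded as Euclidean tensors by means of $P$.
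\item $\cB_{s,y}=\{(x',y')\in\bC^*:\ s/2\leq|x'|\leq2s,\ |y'-y|\leq s\}$ is a \emph{box}. Norms on a box are always taken after rescaling its points to $\cB_{1,0}$. We write $|f|_{s,y}$ for the $C^{0,1/2}$ norm.
\end{itemize}
By \emph{interpolation} we mean the following: a family of functions which is bounded in every $C^l$ and is $O(\eps)$ in $L^2$ is $O(\eps^{1/2})$ in every $C^l$.

\emph{Functions and operators.}
\begin{itemize}
\item The Jacobi operator on normal fields of $\bC^*$ is
\[
L=\p_r^2+\tfrac{m-1}{r}\p_r+\Delta_y-r^{-2}J,
\]
where $J$ is a self-adjoint elliptic operator on $\Sigma$ with discrete spectrum which is bounded below. A real number $\gamma$ is \emph{indicial} if $\gamma(\gamma+m-2)$ is an eigenvalue of $J$. Indicial numbers form a discrete set.
\item For $e\in\R^d$ we have $Je^\perp=0$. The map $e\mapsto e^\perp$ is injective, since otherwise $\bC_0$ would be translation invariant and hence a plane. For a normal field $\phi$ we define $\Pi\phi(r,y)\in\R^d$ by requiring that $(\Pi\phi)^\perp$ is the $L^2(\Sigma)$ projection of $\phi(r\,\cdot,y)$ onto the fields $e^\perp$.
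\item A map $\chi$ from $\bC^*$ to $\R^d$ is \emph{admissible} if $\chi=G+w$, where $G$ depends only on $(r,y)$ and $w$ is normal with $\Pi w=0$. Then $G=\Pi\chi^\perp$ and $w=\chi^\perp-G^\perp$, so $\chi^\perp$ determines $\chi$. We set
\[
\cJ\chi=(\nabla G,\ r\nabla^2G,\ r^{-1}w,\ \nabla w,\ r\nabla^2w),\qquad[\chi]_{s,y}=|\cJ\chi|_{s,y},\qquad\cL\chi=rL\chi^\perp.
\]
The entries of $\cJ\chi$ without $y$-derivatives are denoted by $\cJ_x\chi$.
\end{itemize}
Replacing $\chi$ by $s^{-1}\chi(s\,\cdot)$ replaces $\cJ\chi$ and $\cL\chi$ by $(\cJ\chi)(s\,\cdot)$ and $(\cL\chi)(s\,\cdot)$.

\section{A Partial Hodograph Transformation}\label{sec:trafo}

In this section we parametrize $V_i$ over $\bC^*$ at all scales at which it is close to $\bC$. We use two small constants $0<\delta_0\ll\tau<1/10$. The constant $\tau$ is fixed in the proof of Proposition \ref{prop:trafo}, and $\delta_0$ is subject to finitely many smallness conditions.

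\subsection{Graphical scales}

Let $W=\{\tau<|x|<4,\ |y|<4\}$ and $W'=\{\tau/2<|x|<5,\ |y|<5\}$.

\begin{defi}\label{defi:good}
A pair $(s,y)$ is \emph{$\delta$-graphical} if $(V_i)_{p(y),s}$ agrees in $W$ with the multiplicity one graph of a normal field $v$ on $\bC\cap W'$ with $\|v\|_{C^4}\leq\delta$. Let
\[
\mathcal D=\{(s,y):\ 0<s\leq1,\ |y|\leq1+\sqrt s\}.
\]
The \emph{stopping scale} $\rho_i$ is the infimum of all $\rho>0$ such that every $(s,y)\in\mathcal D$ with $s\geq\rho$ is $\delta_0$-graphical. A pair $(s,y)\in\mathcal D$ is \emph{good} if $s>\rho_i$.
\end{defi}

By (N1) and (V2) we have $\rho_i\to0$. If $(s,y)$ is good, then so is $(s',y)$ for $s\leq s'\leq1$.

\begin{lem}\label{lem:limit}
\begin{itemize}
\item[(i)] If $(s,y_0)$ is good and $|y-y_0|<4s$, then $|g(y)-g(y_0)|\leq\tau s$.
\item[(ii)] If $(s_i,y_i)$ is good for $V_i$, then a subsequence of $(V_i)_{p(y_i),s_i}$ converges to a multiplicity one cone
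\begin{equation}\label{eq:limit}
\{(x+Ay,y):\ x\in\bC',\ y\in\R^k\}.
\end{equation}
Here $A$ is linear with $|A|\leq\tau$, and $\bC'$ is a cone with smooth embedded link. The convergence is smooth away from $\{x=Ay\}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By (N1), $|g(y)-g(y_0)|<4$. If the claim fails, then $p(y)\in p(y_0)+s'W$ for some $s'\in[s,1]$. In this set the density of $V_i$ is at most one, which contradicts (H2).

(ii) By (N2) the limit is a cone of density $\Theta$. In $W$ it is a $C^3$ graph of multiplicity one, so its spine misses $W$. By (i) and (V1) the spine contains a point $(x,y)$ with $|x|\leq\tau$ for every $|y|<4$. Hence it is of the form $\{x=Ay\}$. Every point off the spine can be moved into $W\cap\{y=0\}$ by a translation along the spine and a dilation. This gives \eqref{eq:limit}, and (V2) gives the smooth convergence.
\end{proof}

\subsection{The transformation}

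\begin{prop}\label{prop:trafo}
On the union of the boxes $\cB_{s,y}$ with $(s,y)$ good there is a smooth admissible map $\psi=G+w$ such that
\[
F(x,y)=(x+\psi(x,y),y)
\]
is an immersion into the regular part of $\spt V_i$. For good $(s,y_0)$ it has the following properties.
\begin{itemize}
\item[(i)] If $(s,y_0)$ is $\delta$-graphical, $\delta\leq\delta_0$, then
\[
[\psi]_{s,y_0}+s^{-1}\sup_{\cB_{s,y_0}}|\psi-g(y_0)|\leq C\delta.
\]
Moreover, $\cJ\psi$ is bounded in $C^l(\cB_{s,y_0})$ by a constant $C_l$ for every $l$. The image of the box contains all $(x,y)\in\spt V_i$ with $\frac23s<|x-g(y_0)|<\frac32s$ and $|y-y_0|<s$.
\item[(ii)] The map $\psi(\cdot,y)$ depends only on the slice of $V_i$ at $y$. If a slice is changed by $\eps s$ in the supremum norm, then $\psi$ changes by at most $C\eps s$. A conical slice with vertex $g(y)$ yields a map of the form $g(y)+r\psi_0(\sigma)$.
\item[(iii)] $|r\p_r\cJ\psi|_{s,y_0}+|r\p_y\cJ\psi|_{s,y_0}\leq\eps_i$.
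\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: Construction on one box.} We rescale so that $s=1$ and $p(y_0)=0$. Let $v$ be the field from Definition \ref{defi:good}, and let $c_0>0$ be a small constant depending on $\bC$. Take $G\in\R^d$ with $|G|\leq c_0$, and $(x,y)$ near $\cB_{1,0}$. The implicit function theorem gives a unique normal vector $w^G(x,y)$ of length at most $2c_0$ such that $(x+G+w^G,y)$ lies on the graph of $v$. We have
\[
|w^0|\leq\delta,\qquad\p_Gw^G=-(I-P)+O(c_0+\delta).
\]
Hence, for each $(r,y)$, the map $G\mapsto G+\Pi w^G(r,y)$ is a contraction of $\{|G|\leq c_0\}$ if $\delta_0\ll c_0\ll1$. Let $G(r,y)$ be its fixed point and let $w=w^{G(r,y)}$. Then $\Pi w=0$.

For $v=0$ this construction gives $G=w=0$. Differentiating the defining equations therefore gives $\|G\|_{C^3}+\|w\|_{C^3}\leq C\delta$. Interior estimates for the minimal surface system bound all derivatives of $v$, and hence those of $G$ and $w$. The composition of $F$ with the inverse of the graph map preserves $y$ and is $C^1$ close to the identity. This proves (i). Part (ii) follows from the contraction property, and from the invariance of the construction under translations and dilations.

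\emph{Step 2: Consistency.} If the boxes of two good pairs $(s,y_0)$ and $(\tilde s,\tilde y_0)$ meet, then $\tilde s\leq4s$. Lemma \ref{lem:limit} (i) gives $|g(y_0)-g(\tilde y_0)|\leq5\tau s$. We fix $\tau=c_0/10$. For small $\delta_0$, the solution constructed on the second box then lies in the uniqueness range of the first, so the two agree.

\emph{Step 3: Proof of (iii).} Along any sequence of good pairs, Lemma \ref{lem:limit} (ii) shows that the rescaled maps $\psi$ subconverge smoothly to the map associated with the cone \eqref{eq:limit}. By invariance and uniqueness this map is $Ay+r\psi_0(\sigma)$. Its image under $\cJ$ depends only on $\sigma$, which gives (iii).
\end{proof}

\subsection{The nonlinear equation}\label{sec:equation}

Let $F$ be any map from $\bC^*$ to $\R^{d+k}$ with $\nabla F$ close to $P$. Let $\mathfrak h=F^*\met_i$, and let $\mathfrak c_i$ denote the Christoffel symbols of $\met_i$. The matrix $\pi=(I-P)(\nabla F+I-P)^{-1}$ is the projection onto the normal space of $\bC^*$ along the tangent space of $F$. We define
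\begin{equation}\label{eq:M}
\mathcal M(F)=r\,\pi\,\mathfrak h^{ab}\big(\nabla^2_{ab}F+\mathfrak c_i(F)(\nabla_aF,\nabla_bF)\big).
\end{equation}
This is $r\pi$ applied to the mean curvature vector, so $F$ is minimal if and only if $\mathcal M(F)=0$.

For the inclusion of $\bC^*$, both $\nabla F$ and $r\nabla^2F$ depend only on $\sigma$. The map of Proposition \ref{prop:trafo} therefore satisfies an equation
\begin{equation}\label{eq:N}
\mathcal N(\sigma,r,F,\cJ\psi)=0.
\end{equation}
The function $\mathcal N$ is smooth up to $r=0$. On bounded sets it differs by $O(\lambda_i)$, in every $C^l$, from the function $\mathcal N^0(\sigma,\cJ\psi)$ which belongs to the Euclidean metric. Since $\bC$ is minimal, $\mathcal N^0(\sigma,0)=0$, and tangential variations do not contribute to the linearization. Thus
\begin{equation}\label{eq:lin}
D_{\cJ}\mathcal N^0(\sigma,0)\,\cJ\chi=\cL\chi.
\end{equation}

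\section{Function Spaces}\label{sec:spaces}

All our linear estimates rest on one Liouville theorem, which is proved in Section \ref{sec:liouville}.

\begin{lem}\label{lem:liouville}
Let $\gamma\in(0,1)\cup(1,2)$ be non-indicial. If $\chi$ is admissible on $\bC^*$, $\cL\chi=0$ and $|\cJ\chi|\leq Cr^{\gamma-1}$, then $\cJ\chi=0$.
\end{lem}

\subsection{A local estimate}

For $R\geq2$ let
\[
\mathcal R(s,y)=\{(s',y'):\ s/R\leq s'\leq Rs,\ |y'-y|\leq Rs\}.
\]

\begin{prop}\label{prop:local}
Let $\gamma$ be as in Lemma \ref{lem:liouville}. There are $R\geq2$ and $\eps_\gamma,C>0$ with the following property. Suppose that $\chi$ is admissible and of class $C^{2,1/2}$ on the boxes $\cB_{s',y'}$ with $(s',y')\in\mathcal R(s,y)$, and that on these boxes
\begin{equation}\label{eq:pert}
|\cL\chi|_{s',y'}\leq\eps_\gamma[\chi]_{s',y'}+K(s')^{\gamma-1}.
\end{equation}
Then $Q(s',y'):=(s')^{1-\gamma}[\chi]_{s',y'}$ satisfies
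\begin{equation}\label{eq:local}
Q(s,y)\leq\tfrac12\sup_{\mathcal R(s,y)}Q+CK.
\end{equation}
In particular, if \eqref{eq:pert} holds on all boxes and $Q$ is bounded, then $\sup Q\leq2CK$.
\end{prop}

\begin{proof}
By scaling we may take $(s,y)=(1,0)$. If the claim fails, there are counterexamples $\chi_j=G_j+w_j$ for $R=C=\eps_\gamma^{-1}=j$. We normalize them so that $Q(1,0)=1$ and $G_j(1,0)=0$. Then $Q\leq2$ on $\mathcal R(1,0)$ and $K\leq1/j$, so $\cL\chi_j\to0$ in $C^{0,1/2}_{loc}(\bC^*)$.

A subsequence converges in $C^2_{loc}$ to a map $\chi$ as in Lemma \ref{lem:liouville}. By the Schauder estimate for $L$, the fields $\chi_j^\perp$ converge in $C^{2,1/2}_{loc}$, and hence so do $G_j$ and $w_j$. Therefore $[\chi]_{1,0}=1$, a contradiction.
\end{proof}

\subsection{Spaces with limits at the edge}

The nonlinear equation asks for boundedness of $\cJ\psi$. This corresponds to the excluded weight $\gamma=1$. We recover it in spaces of functions which have limits as $r\to0$.

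\begin{defi}\label{defi:spaces}
Let $\alpha\in(0,1)$ be such that $\alpha$ and $1+\alpha$ are non-indicial. Let $|f|'_{s,y}$ be the supremum of the $C^{0,1/2}$ norms of $f$ on the slices $\{y'=\mathrm{const}\}$ of $\cB_{s,y}$. The space $\cY$ consists of the functions on the union of the boxes with $s\leq1/2$, $|y|\leq1/2$ which have continuous derivatives in $r$ and $y$, and for which
\[
\|f\|_{\cY}=\sup_{s\leq1/2,\ |y|\leq1/2}\Big(|f|_{s,y}+s^{-\alpha}|r\p_yf|_{s,y}+s^{-\alpha}|r\p_rf|'_{s,y}\Big)<\infty.
\]
The space $\cX$ consists of the admissible maps $\chi$ which vanish outside $\{r\leq1/4,\ |y|\leq1/4\}$ and satisfy $\|\chi\|_{\cX}:=\|\cJ\chi\|_{\cY}<\infty$.
\end{defi}

By the product rule $\cY$ is a Banach algebra. It contains $r$, $y$ and the smooth functions of $\sigma$. Integration in $r$ gives $\|\chi\|_{\cY}\leq C\|\chi\|_{\cX}$, and $\cX$ is a Banach space. The operator $\cL:\cX\to\cY$ is bounded. We extend elements of $\cX$ by zero to $\bC^*$.

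\begin{prop}\label{prop:lower}
For all $\chi\in\cX$ we have $\|\chi\|_{\cX}\leq C\|\cL\chi\|_{\cY}$.
\end{prop}

\begin{proof}
Let $f=\cL\chi$ and $K=\|f\|_{\cY}$.

\emph{Step 1: Tangential derivatives.} The map $\p_y\chi$ is admissible and $\cL\p_y\chi=\p_yf$. Moreover, $s^{1-\alpha}[\p_y\chi]_{s,y}$ is bounded, as $\chi\in\cX$. Proposition \ref{prop:local} with $\gamma=\alpha$ gives
\begin{equation}\label{eq:step1}
s[\p_y\chi]_{s,y}\leq CKs^\alpha.
\end{equation}
This controls $r\p_y\cJ\chi$. It also controls $r\p_r$ of those entries of $\cJ\chi$ which contain a $y$-derivative.

\emph{Step 2: Radial derivatives.} Fix $y_0$ and let $\zeta=(r\p_r\chi-\chi)(\cdot,y_0)$, extended to be independent of $y$. This map is admissible. Differentiating the scaling relation of Section \ref{sec:notation} in $s$, we find
\[
\cJ\zeta=r\p_r\cJ_x\chi(\cdot,y_0),\qquad\cL\zeta=r\p_r\big(f-r\Delta_y\chi^\perp\big)(\cdot,y_0).
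\]
Thus $s^{-\alpha}[\zeta]_{s,y}$ is bounded, and $|\cL\zeta|_{s,y}\leq CKs^\alpha$ by \eqref{eq:step1}. Proposition \ref{prop:local} with $\gamma=1+\alpha$ gives $[\zeta]_{s,y}\leq CKs^\alpha$. Together with Step 1 we obtain $|r\p_r\cJ\chi|'_{s,y}\leq CKs^\alpha$.

\emph{Step 3: Conclusion.} Integrating this bound from $r=1$ gives $|\cJ\chi|'_{s,y}\leq CK$. The H\"older continuity in $y$ follows from \eqref{eq:step1}.
\end{proof}

\section{Asymptotics at the Singular Set}\label{sec:asymp}

In this section we show that $\rho_i=0$ and determine the behavior of $\psi$ as $r\to0$.

\subsection{Decay of the tangential dependence}

\begin{prop}\label{prop:decay}
If $(\rho,y_0)$ is good and $\rho\leq s\leq1$, then
\begin{equation}\label{eq:decay}
s[\p_y\psi]_{s,y_0}\leq\eps_i\big(s^\alpha+(\rho/s)^\alpha\big).
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{prop:trafo} (iii) the left hand side is at most $\eps_i$. Taking a geometric mean, it suffices to bound it by $C\Lambda^{-\alpha}$, where $\Lambda=\min\{1/s,s/\rho\}^{1/4}$. We may assume that $\Lambda$ is large.

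\emph{Step 1: The available region.} All pairs $(s',y')$ with $s/\Lambda\leq s'\leq\Lambda s$ and $|y'-y_0|\leq\Lambda s$ are good. Indeed, $s'\geq\Lambda^3\rho\geq4\rho$ and $s\leq\Lambda^{-4}$. Hence $s'\leq1$ and
\[
\sqrt{s'}-\sqrt\rho\geq\tfrac12\sqrt{s/\Lambda}\geq\Lambda s.
\]

\emph{Step 2: The equation for differences.} Let $|h|\leq s$ and $\chi(x,y)=\psi(x,y+h)-\psi(x,y)$. For the pairs of Step 1 with $|y'-y_0|\leq(\Lambda-1)s$, Proposition \ref{prop:trafo} (i) gives
\[
[\chi]_{s',y'}\leq C\min\{1,|h|/s'\},\qquad|\chi|_{s',y'}\leq C|h|.
\]
We subtract the equations \eqref{eq:N} at $y+h$ and at $y$, and use \eqref{eq:lin}. This yields
\begin{equation}\label{eq:diff}
|\cL\chi|_{s',y'}\leq(C\delta_0+\eps_i)[\chi]_{s',y'}+C|h|.
\end{equation}

\emph{Step 3: Iteration.} Fix a non-indicial $\gamma\in(0,1)$, and require $C\delta_0\leq\eps_\gamma/2$. The function $Q(s',y')=(s'/s)^{1-\gamma}[\chi]_{s',y'}$ is at most $C$ by Step 2. By \eqref{eq:diff}, it satisfies \eqref{eq:local} with $K=C\Lambda s\leq C\Lambda^{-3}$.

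Let $l$ be the largest integer with $4R^l\leq\Lambda$. Starting at $(s,y_0)$, we can apply \eqref{eq:local} $l$ times without leaving the region of Step 2, because $y$ moves by at most $2R^ls$. We obtain
\[
[\chi]_{s,y_0}\leq C2^{-l}+C\Lambda^{-3}\leq C\Lambda^{-\alpha}.
\]
Finally, take $h=tse_j$ with $t\in(0,1)$. Taylor's formula and Proposition \ref{prop:trafo} (i) give $s[\p_{y_j}\psi]_{s,y_0}\leq C(t^{-1}\Lambda^{-\alpha}+t)$. We choose $t=\Lambda^{-\alpha/2}$.
\end{proof}

\subsection{The stopping scale vanishes}

The following lemma prevents the slices from drifting away from $\bC_0$. It is proved in Section \ref{sec:loj}.

\begin{lem}\label{lem:loj}
There is $\delta_1>0$ with the following property. Let $t_*\in(0,\infty]$, $\eps\in(0,1)$ and $f(t)=\eps(e^{-\alpha t}+e^{\alpha(t-t_*)})$. Let $S\subset\R^d$ be the submanifold of the points
\[
x=e^{-t}\frac{\sigma+v(t,\sigma)}{\sqrt{1+|v(t,\sigma)|^2}},\qquad0\leq t<t_*,\ \sigma\in\Sigma,
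\]
where $v(t,\cdot)$ is a smooth normal field. Suppose that $\|v\|_{C^4}\leq\delta_1$ and $\|\p_tv\|_{C^1}\leq\eps$, and that the mean curvature of $S$ satisfies $|x||H|+|x|^2|\nabla H|\leq f(t)$. Then
\[
\int_0^{t_*}\|\p_tv\|_{L^2(\Sigma)}\,dt\leq C\eps^\vartheta.
\]
If $t_*=\infty$, then $v(t)$ converges to a critical point $v_\infty$ of $\mathcal A$ with $\mathcal A(v_\infty)=\mathcal A(0)$. If in addition $\bC_0$ is integrable, then $\|v(t)-v_\infty\|_{L^2}\leq Ce^{-\alpha't}$. The constants $C,\alpha'>0$ depend only on $\bC_0$ and $\alpha$.
\end{lem}

\begin{prop}\label{prop:allscales}
For large $i$ we have $\rho_i=0$, and every pair in $\mathcal D$ is $\eps_i$-graphical. In particular, $[\psi]_{s,y}\leq\eps_i$ on $\mathcal D$.
\end{prop}

\begin{proof}
We first show that every limit in Lemma \ref{lem:limit} (ii) equals $\bC$. Let $(\rho,y_0)$ be a good pair, depending on $i$, and put $f(r)=\eps_i(r^\alpha+(\rho/r)^\alpha)$.

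\emph{Step 1: The tilt.} Let $A_*=\nabla_yG(\sqrt\rho,y_0)$. The integral of $f(r')/r'$ between $r$ and $\sqrt\rho$ is at most $Cf(r)$. Hence \eqref{eq:decay} implies that, for $y=y_0$ and $\rho/2\leq r\leq2$,
\begin{equation}\label{eq:tilt}
|\nabla_y\psi-A_*|+r|\nabla\nabla_y\psi|+r^2|\nabla^2\nabla_y\psi|\leq Cf(r).
\end{equation}
At $r=1$ we have $\nabla_y\psi\to0$ as $i\to\infty$. Therefore $A_*\to0$, and also $\nabla_y\psi\to0$ at $r=\rho$. Thus $A=0$ in \eqref{eq:limit}.

\emph{Step 2: The slice is almost minimal.} Consider the cylinder
\[
F_*(x,y)=\big(x+\psi(x,y_0)+A_*(y-y_0),\,y\big)
\]
and the constant metric $\met_*=\met_i(p(y_0))$. At $y=y_0$, by \eqref{eq:tilt}, the quantities $\nabla F_*$, $r\nabla^2F_*$, $r^2\nabla^3F_*$ differ from those of $F$ by $O(f)$. There we also have
\[
|\met_i(F)-\met_*|+r|\p\met_i|+r^2|\p^2\met_i|\leq C\lambda_ir,
\]
which is at most $f$ after enlarging $\eps_i$. As $F$ is minimal, the mean curvature of $F_*$ with respect to $\met_*$ satisfies $r|H|+r^2|\nabla H|\leq Cf$.

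Choose a linear map $\Xi:\R^{d+k}\to\R^d$ with kernel $\{(A_*y,y)\}$ which is isometric on the $\met_*$-orthogonal complement of this kernel. By Step 1 we can arrange that $\Xi$ converges to the standard projection. Let $S$ be the image of the slice $F(\cdot,y_0)-p(y_0)$ under $\Xi$. The cylinder $F_*$ is congruent to $S\times\R^k$, so the mean curvature of $S$ obeys the same bound.

\emph{Step 3: The link.} We write $S$ as in Lemma \ref{lem:loj}, with $t_*=\log(1/\rho)$. Then $\|v\|_{C^4}\leq C\delta_0+\eps_i\leq\delta_1$ if $\delta_0$ is small. By Lemma \ref{lem:limit} (ii), the rescalings of the slice about $g(y_0)$ are smoothly close to cones, uniformly over all good pairs. Hence $\|\p_tv\|_{C^1}\leq\eps_i$. Since $v(0)\to0$, Lemma \ref{lem:loj} yields $\sup_t\|v(t)\|_{L^2}\to0$. Thus $\bC'=\bC_0$ in \eqref{eq:limit}, and the limit is $\bC$.

\emph{Step 4: Conclusion.} By Steps 1 and 3 and the smooth convergence, there is a null sequence $\eps_i$ such that $(s,y_0)$ is $\eps_i$-graphical whenever $(\rho,y_0)$ is good and $\rho/4\leq s\leq\rho$. Suppose that $\rho_i>0$. Then some $(s,y_0)\in\mathcal D$ with $\rho_i/2\leq s\leq\rho_i$ is not $\delta_0$-graphical. But $(2\rho_i,y_0)$ is good, so this is impossible once $\eps_i\leq\delta_0$. Hence $\rho_i=0$ and all pairs in $\mathcal D$ are good.
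\end{proof}

\subsection{Tangent cones}

Letting $\rho\to0$ in \eqref{eq:decay} we obtain
\begin{equation}\label{eq:decay0}
s[\p_y\psi]_{s,y}\leq\eps_is^\alpha\qquad\text{for }0<s\leq1,\ |y|\leq1.
\end{equation}

\begin{prop}\label{prop:cones}
For large $i$ the following holds in $\{|x|<1,\ |y|<1\}$.
\begin{itemize}
\item[(i)] The singular set of $V_i$ is the graph of $g$, and $g$ is of class $C^1$. At each of its points the density and the tangent cone are as stated in Theorem \ref{thm:main} (i).
\item[(ii)] If $\bC_0$ is integrable or \eqref{eq:rate} holds, then there is a map $\psi_0$ with
\begin{equation}\label{eq:expansion}
|\psi(r\sigma,y)-g(y)-r\psi_0(\sigma,y)|\leq Cr^{1+\alpha}.
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
(i) Every point $(x,y)$ with $x\neq g(y)$ lies in $p(y)+sW$ for some $s\leq1$. So $V_i$ is regular with multiplicity one off the graph of $g$. By Proposition \ref{prop:trafo} (i) its support there is covered by $F$.

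As $r\to0$ we have $\psi\to g$ uniformly. By \eqref{eq:decay0}, $\nabla_y\psi$ converges uniformly to a function of $y$. Hence $g\in C^1$, and $\nabla_y\psi$ extends continuously to $r=0$ with the values $\nabla g$.

Fix $y_0$ and let $p=p(y_0)$. We repeat Steps 2 and 3 of the previous proof with $\rho=0$, $A_*=\nabla g(y_0)$ and $t_*=\infty$. By Lemma \ref{lem:loj} and interpolation, the rescalings of the slice at $y_0$ converge smoothly to a cone. Using Proposition \ref{prop:trafo} (ii) and the continuity of $\nabla_y\psi$, we infer that
\[
s^{-1}\big(F(sx,y_0+sy)-p\big)\to\big(x+r\psi_0(\sigma,y_0)+\nabla g(y_0)y,\ y\big)\quad\text{as }s\to0.
\]
The convergence is uniform on bounded sets and smooth for $r>0$. So the image of this limit, with multiplicity one, is the only tangent cone at $p$. In the metric $\met_i(p)$ it is the product of the tangent plane to the graph of $g$ and the cone given by $v_\infty$. As $\mathcal A(v_\infty)=\mathcal A(0)$, its density is $\Theta>1$. In particular, the cross section is a regular cone and $p$ is singular.

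(ii) In both cases the slice at $y_0$ lies, at distance $r$ from $g(y_0)$, within $Cr^{1+\alpha}$ of the slice of the tangent cone. In the integrable case this follows from Lemma \ref{lem:loj} and interpolation. Under \eqref{eq:rate} it holds because $\bC_p$ is invariant along $\{(\nabla g(y_0)y,y)\}$. Now apply Proposition \ref{prop:trafo} (ii).
\end{proof}

\section{Regularity of the Singular Set}\label{sec:reg}

\subsection{Smoothness}

For a general cone, tangential derivatives of $\cJ\psi$ need not be bounded. We show that each of them costs only a small power of $r$.

\begin{prop}\label{prop:smooth}
For every integer $l\geq1$, the map $g_i$ is of class $C^l$ in $\{|y|<1/2\}$ if $i$ is large enough.
\end{prop}

\begin{proof}
Choose $\kappa>0$ such that $l\kappa<1$ and $[1-l\kappa,1)$ contains no indicial number. We fix $i$ so large that the factors $\eps_i$ below are smaller than $\eps_\gamma$ for $\gamma=1-\kappa,\dots,1-l\kappa$. Let $R_j=\frac12+2^{-j-1}$. We prove by induction on $j\leq l$ that
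\begin{equation}\label{eq:induction}
[\p_y^j\psi]_{s,y}\leq Cs^{-j\kappa}\qquad\text{for }0<s\leq1,\ |y|\leq R_j.
\end{equation}
For $j=0$ this is Proposition \ref{prop:allscales}. Let $j\geq1$, and assume the claim for all smaller orders.

\emph{Step 1: The equation.} Let $\bar R=(R_j+R_{j-1})/2$ and $0<|h|\leq R_{j-1}-\bar R$. For a derivative $\p_y^\mu$ of order $j-1$ put
\[
\chi=|h|^{-1}\big(\p_y^\mu\psi(x,y+h)-\p_y^\mu\psi(x,y)\big).
\]
We apply $\p_y^\mu$ and the same difference quotient to \eqref{eq:N}.

The only term which contains $\cJ\chi$ is linear in it. By \eqref{eq:lin} and Proposition \ref{prop:allscales}, its coefficient is $\eps_i$-close to that of $\cL$. Every other term is a bounded coefficient times a product of $y$-derivatives or difference quotients of $F$ and $\cJ\psi$, of total order at most $j$. In these products the factors coming from $\cJ\psi$ have order less than $j$. A factor of order $j'\geq1$ coming from $F$ is controlled by $1+[\p_y^{j'-1}\psi]$. Thus the induction hypothesis gives
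\[
|\cL\chi|_{s,y}\leq\eps_i[\chi]_{s,y}+Cs^{-j\kappa}\qquad\text{for }s\leq1,\ |y|\leq\bar R,
\]
with $C$ independent of $h$.

\emph{Step 2: Absorption.} Let $Q(s,y)=s^{j\kappa}[\chi]_{s,y}$ and $\omega(y)=\bar R-|y|$. The induction hypothesis gives $Q\leq C/|h|$, so $M=\sup\omega^jQ$ is finite. Proposition \ref{prop:trafo} (i) gives $Q\leq Cs^{-j}$, uniformly in $h$.

Let $c>0$ be small. If $s\geq c\,\omega(y)$, then $\omega^jQ\leq Cc^{-j}$. If $s<c\,\omega(y)$, then $s'\leq1$ and $\omega(y')^j\geq\frac34\omega(y)^j$ for all $(s',y')\in\mathcal R(s,y)$. In that case Proposition \ref{prop:local} with $\gamma=1-j\kappa$ gives $\omega^jQ\leq\frac23M+C$. Hence $M\leq C$, uniformly in $h$. Letting $h\to0$ proves \eqref{eq:induction}.

\emph{Step 3: Conclusion.} By \eqref{eq:induction}, $|\p_r\p_y^jG|\leq Cr^{-l\kappa}$ for $j\leq l$, which is integrable in $r$. So $G(r,\cdot)$ converges in $C^l$ as $r\to0$, and its limit is $g$.
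\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Only the smoothness remains to be shown. By Proposition \ref{prop:cones} (i), after an affine change of coordinates, (H1) and (H2) hold at every point of $\Gamma$ in a fixed neighborhood of the origin. By Proposition \ref{prop:smooth}, $\Gamma$ is of class $C^l$ near each such point, for every $l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
By dimension reduction \cite{SimGMT,Sim95}, every singular point outside a set of Hausdorff dimension at most $n-8$ has a multiplicity one tangent cone $\bC_0\times\R^{n-7}$. Here $\bC_0\subset\R^8$ is an area minimizing regular cone. Such points are therefore dense in $S$.

The links of these cones with bounded density form a smoothly compact set, by the compactness theorem for minimizing boundaries and (V2). By \eqref{eq:LS} their area is locally constant on this set. So only finitely many densities occur below any bound.

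Given a nonempty, relatively open $S'\subset S$, we can thus choose, among the points of $S'$ with such a tangent cone, a point $p$ of least density. By upper semicontinuity, $\Theta_V\geq\Theta_V(p)$ on all of $S'$. Then $T_pS$ is the axis, and (H1) and (H2) hold at $p$. Theorem \ref{thm:main} (i) gives the claim near $p$.
\end{proof}

\subsection{Analyticity}

We replace the implicit function theorem of \cite{KRS} by the following lemma, which is proved in Section \ref{sec:analytic}.

\begin{lem}\label{lem:analytic}
Let $\cX,\cY$ be Banach spaces. Let $\mathcal G$ be a real analytic map from a neighborhood of the origin in $\R^k\times\cX$ to $\cY$, with $\mathcal G(0,0)=0$. Suppose that $B=D_\chi\mathcal G(0,0)$ satisfies $\|\chi\|\leq C\|B\chi\|$ for all $\chi\in\cX$. If $\mathcal G(a,\chi_a)=0$ and $\|\chi_a\|\leq C|a|$ for all small $a$, then $a\mapsto\chi_a$ is real analytic near $a=0$.
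\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii) and Theorem \ref{thm:rate}]
In both cases \eqref{eq:expansion} holds.

\emph{Step 1: Smallness of $\psi$.} Applying $\Pi$ to the normal part of \eqref{eq:expansion} gives the same expansion for $G$ and $w$ separately. Interpolation along slices then shows that $r\p_r\cJ_x\psi=O(r^\alpha)$. The remaining entries of $r\p_r\cJ\psi$, and all of $r\p_y\cJ\psi$, are $O(r^\alpha)$ by \eqref{eq:decay0}. We combine this with Proposition \ref{prop:trafo} (iii) and Proposition \ref{prop:allscales}, and interpolate. For $s\leq1/2$ and $|y|\leq1/2$ we obtain
\begin{equation}\label{eq:small}
\|\cJ\psi\|_{C^1(\cB_{s,y})}+s^{-\alpha}\|(r\p_r\cJ\psi,\ r\p_y\cJ\psi)\|_{C^1(\cB_{s,y})}\leq\eps_i.
\end{equation}
We decrease $\alpha$ so that it is allowed in Definition \ref{defi:spaces}, and keep it fixed from now on. Then $\|\cJ\psi\|_{\cY}\leq\eps_i$ and $\|F\|_{\cY}\leq C$.

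\emph{Step 2: A localized translation.} Let $\eta=\eta(r,y)$ be a smooth cut-off function which equals one for $r,|y|\leq1/8$ and is supported in $\{r<1/4,\ |y|<1/4\}$. For small $a\in\R^k$ consider the diffeomorphism $\Phi_a(x,y)=(x,y+\eta a)$ of $\bC^*$.

As $\eta$ is independent of $\sigma$, the map $\chi_a=\psi\circ\Phi_a-\psi$ is admissible. It vanishes outside the support of $\eta$. By \eqref{eq:small} and the chain rule, $\chi_a\in\cX$ and $\|\chi_a\|_{\cX}\leq C\eps_i$. With $\mathcal M$ as in \eqref{eq:M} we define
\[
\mathcal G(a,\chi)=\mathcal M\big(x+\psi+\chi,\ y+\eta a\big).
\]
For $\chi=\chi_a$ the argument of $\mathcal M$ is $F\circ\Phi_a$, a reparametrization of a minimal immersion. Hence $\mathcal G(a,\chi_a)=0$, and in particular $\mathcal G(0,0)=0$.

\emph{Step 3: Mapping properties.} Let $\tilde F=(x+\psi+\chi,y+\eta a)$. The expression $\mathcal M(\tilde F)$ is obtained from
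\[
P,\qquad\nabla\tilde F,\qquad r\nabla^2\tilde F,\qquad\met_i(\tilde F),\qquad r\,\mathfrak c_i(\tilde F)
\]
by sums, products and inverses of matrices close to the identity. Here $\tilde F$, $\nabla\tilde F$ and $r\nabla^2\tilde F$ are bounded affine functions of $(a,\chi)$ with values in $\cY$. For large $i$ the Taylor series of $\met$ at the origin, evaluated at $\lambda_i\tilde F$, converges in the Banach algebra $\cY$. The same is true for the Christoffel symbols.

Therefore $\mathcal G$ is real analytic from a ball in $\R^k\times\cX$ to $\cY$, and the radius of this ball is independent of $i$. By \eqref{eq:lin} and Step 1,
\[
\|D_\chi\mathcal G(a,\chi)-\cL\|_{\cX\to\cY}\leq C\big(|a|+\|\chi\|_{\cX}+\eps_i\big).
\]

\emph{Step 4: Conclusion.} We fix a large $i$ and take $a$ small. By Step 3 and Proposition \ref{prop:lower}, the operator $D_\chi\mathcal G(0,0)$ is bounded below. For the same reason,
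\[
\|\chi_a\|_{\cX}\leq C\|\mathcal G(a,\chi_a)-\mathcal G(a,0)\|_{\cY}=C\|\mathcal G(a,0)\|_{\cY}\leq C|a|.
\]
By Lemma \ref{lem:analytic}, the map $a\mapsto\chi_a\in\cX$ is analytic near zero. The map $\chi\mapsto\lim_{r\to0}\chi(r\sigma,0)$ is bounded and linear on $\cX$, and it sends $\chi_a$ to $g(a)-g(0)$. Hence $g$ is real analytic near the origin.
\end{proof}

\section{Appendix}\label{sec:append}

\subsection{Proof of Lemma \ref{lem:liouville}}\label{sec:liouville}

\begin{proof}
Write $\chi=G+w$. Since $J$ is self-adjoint and annihilates the fields $e^\perp$, the equations $LG^\perp=0$ and $Lw=0$ hold separately.

\emph{Step 1: The center.} The first equation says that $G$, regarded as a function on $(\R^m\setminus\{0\})\times\R^k$ which is radial in the first variable, is harmonic. As $|\nabla G|\leq Cr^{\gamma-1}$ with $\gamma>0$, it is bounded on bounded sets. Since $m\geq2$, it extends to an entire harmonic function. If $\gamma<1$, averaging over large balls gives $\nabla G=0$. If $1<\gamma<2$, then $\nabla G$ grows sublinearly and is therefore constant. It vanishes at $r=0$, so again $\nabla G=0$.

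\emph{Step 2: The normal part.} Let $u(r,y)$ be the coefficient of $w$ with respect to an eigenfunction of $J$ with eigenvalue $\lambda$. Then
\begin{equation}\label{eq:mode}
\p_r^2u+\tfrac{m-1}{r}\p_ru+\Delta_yu-\lambda r^{-2}u=0,\qquad|u|+r|\nabla u|\leq Cr^\gamma.
\end{equation}
Let $\mu^2=\lambda+(\frac m2-1)^2$ with $\operatorname{Re}\mu\geq0$, and let $\mathsf B$ be one of the modified Bessel functions $I_\mu$, $K_\mu$. For $\varphi\in C_c^\infty(\R^k\setminus\{0\})$ the function
\[
Z(r,y)=r^{1-m/2}\int e^{\mathrm iy\cdot\xi}\varphi(\xi)\,\mathsf B(r|\xi|)\,d\xi
\]
is a Schwartz function of $y$ and solves the equation in \eqref{eq:mode}. Hence
\[
\mathcal W=r^{m-1}\int(Z\p_ru-u\p_rZ)\,dy
\]
is independent of $r$.

For $\mathsf B=K_\mu$, the $L^1$ norms of $Z$ and $\p_rZ$ decay exponentially as $r\to\infty$, so $\mathcal W=0$. For $\mathsf B=I_\mu$, all functions $(z\p_z)^jI_\mu(z)$ are bounded as $z\to0$. Thus $\|Z\|_{L^1}+r\|\p_rZ\|_{L^1}\leq Cr^{1-m/2}$ for $r\leq1$, and $|\mathcal W|\leq Cr^{m/2-1+\gamma}$. Letting $r\to0$ gives $\mathcal W=0$ in this case too.

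The Wronskian of $I_\mu$ and $K_\mu$ has no zeros. So at any fixed $r$, a sum of two such solutions has $Z=0$, while the Fourier transform of $\p_rZ$ is an arbitrary element of $C_c^\infty(\R^k\setminus\{0\})$. It follows that the Fourier transform of $u(r,\cdot)$ is supported at the origin. Being bounded in $y$, the function $u$ is therefore independent of $y$.

Now \eqref{eq:mode} is an Euler equation. None of its exponents has real part $\gamma$: the real ones are indicial, and the others have real part $1-m/2\leq0$. Since $|u|\leq Cr^\gamma$ on all of $(0,\infty)$, we conclude that $u=0$. Hence $w=0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:loj}}\label{sec:loj}

\begin{proof}
We write $v'=\p_tv$, and $\|\cdot\|$ for the norm of $L^2(\Sigma)$. Intervals of bounded length contribute at most $C\eps$ to the integral, so we may assume $t_*>4$. For $1\leq t\leq t_*-1$ let
\[
b(t)^2=\int_{t-1}^{t+1}\big(\|v'\|^2+f^2\big)\leq C\eps^2.
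\]
Note that $f\leq Cb(t)$ on $[t-1,t+1]$.

\emph{Step 1: The gradient of the area.} Let $\pi$ be the projection onto the normal space of $\bC_0$ along the tangent space of $S$. In terms of $v$, the quantity $e^{-t}\pi H$ is a quasilinear elliptic expression in $(t,\sigma)$ which does not depend explicitly on $t$. For fields independent of $t$, its length is comparable to $|\mathcal A'(v)|$. Hence
\[
|\mathcal A'(v(t))|\leq C\big(|v'|+|\nabla_{t,\sigma}v'|+f\big).
\]
Differentiating in $t$, we see that $v'$ solves a linear elliptic system with $C^1$ bounded coefficients and a right hand side of size $Cf$. The interior $W^{2,2}$ estimate and the trace theorem give
\begin{equation}\label{eq:grad}
\|v'(t)\|+\|\mathcal A'(v(t))\|\leq Cb(t).
\end{equation}

\emph{Step 2: A monotone quantity.} Let $x^T$ and $x^N$ be the parts of $x$ which are tangent and normal to $S$. Then $|x^N|/|x|$ is comparable to $|v'|$. Put
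\[
\mathcal F(t)=e^{mt}\int_{S\cap\{|x|=e^{-t}\}}|x^T|=\mathcal A(v(t))+O\big(\|v'(t)\|^2\big).
\]
For $t_1<t_2$, the divergence theorem for the vector field $x/|x|^m$ gives
\[
\mathcal F(t_1)-\mathcal F(t_2)=\int_{S\cap\{e^{-t_2}<|x|<e^{-t_1}\}}\Big(m\frac{|x^N|^2}{|x|^{m+2}}+\frac{H\cdot x^N}{|x|^m}\Big).
\]
For a sufficiently large constant $C_1$, the function
\[
E(t)=\mathcal F(t)-\mathcal A(0)+C_1\int_t^{t_*/2}f^2
\]
therefore has the property that $-E'$ is comparable to $\|v'\|^2+f^2$. In particular,
\begin{equation}\label{eq:drop}
C^{-1}b(t)^2\leq E(t-1)-E(t+1)\leq Cb(t)^2.
\end{equation}
By the form of $f$, the integral in the definition of $E$ is at most $Cf(t)^2$ in absolute value. Combining \eqref{eq:LS}, \eqref{eq:grad} and \eqref{eq:drop} with $2(1-\vartheta)\geq1$, we obtain
\begin{equation}\label{eq:LE}
|E|^{1-\vartheta}\leq Cb(t)\qquad\text{on }[t-1,t+1].
\end{equation}

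\emph{Step 3: Summation.} Let $\Psi(e)=\operatorname{sgn}(e)|e|^\vartheta$. By \eqref{eq:LE} we have $\Psi'\geq(Cb(t))^{-1}$ between $E(t+1)$ and $E(t-1)$. With \eqref{eq:drop} this gives
\[
b(t)\leq C\big(\Psi(E(t-1))-\Psi(E(t+1))\big).
\]
We sum over odd integers $t$. As $|E|\leq C\eps$ by \eqref{eq:LE}, the sum of the $b(t)$ is at most $C\eps^\vartheta$. The Cauchy--Schwarz inequality then gives the first claim.

If $t_*=\infty$, then $b(t)\to0$ and $v(t)$ converges in $L^2$, hence in $C^3$. The limit is critical by \eqref{eq:grad}, and it has area $\mathcal A(0)$ by \eqref{eq:LS}. Moreover, $E$ decreases to zero. If $\vartheta=1/2$, then \eqref{eq:drop} and \eqref{eq:LE} give $E(t+1)\leq C(E(t-1)-E(t+1))$, so $E$ decays exponentially. Summing as above from $t$ onwards, we obtain $\|v(t)-v_\infty\|\leq CE(t)^{1/2}\leq Ce^{-\alpha't}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:analytic}}\label{sec:analytic}

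\begin{proof}
Let $\mathcal H(a,\chi)=B\chi-\mathcal G(a,\chi)$. Then $B\chi_a=\mathcal H(a,\chi_a)$ and $\|D_\chi\mathcal H\|\leq C(|a|+\|\chi\|)$. The range of $B$ is closed, and $B^{-1}$ is bounded on it.

\emph{Step 1: An asymptotic expansion.} Suppose that $\chi_a=q(a)+O(|a|^{l+1})$ for an $\cX$-valued polynomial $q$ of degree at most $l$ with $q(0)=0$. This is true for $l=0$. Then
\[
B\chi_a=\mathcal H(a,q(a))+O(|a|^{l+2})=\tilde q(a)+O(|a|^{l+2}),
\]
where $\tilde q$ is a polynomial of degree at most $l+1$. The image of $\tilde q$ in the quotient $\cY/B\cX$ is $O(|a|^{l+2})$, so it vanishes. Hence $\chi_a=B^{-1}\tilde q(a)+O(|a|^{l+2})$.

By induction, $\chi_a$ has an asymptotic expansion $\sum_{l\geq1}\chi^{(l)}(a)$ into homogeneous polynomials. Here $B\chi^{(l)}$ is the part of degree $l$ of $\mathcal H(a,\sum_{l'<l}\chi^{(l')}(a))$.

\emph{Step 2: Convergence.} For some $M$, the term of degree $j$ in $a$ and $j'$ in $\chi$ in the Taylor series of $\mathcal H$ is a multilinear map of norm at most $M^{j+j'}$. The terms with $(j,j')=(0,0)$ and $(0,1)$ are absent. By induction, $\|\chi^{(l)}(a)\|\leq c_l|a|^l$, where $c(t)=\sum_{l\geq1}c_lt^l$ is the power series which solves
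\[
c=C\sum_{(j,j')\neq(0,0),(0,1)}M^{j+j'}t^jc^{j'}.
\]
This series converges near $t=0$, by the scalar analytic implicit function theorem. Thus $\tilde\chi_a=\sum_l\chi^{(l)}(a)$ is analytic near $a=0$.

The analytic map $a\mapsto\mathcal G(a,\tilde\chi_a)$ vanishes to infinite order at zero, so it vanishes near zero. Finally,
\[
\|\chi_a-\tilde\chi_a\|\leq C\|\mathcal H(a,\chi_a)-\mathcal H(a,\tilde\chi_a)\|\leq C|a|\,\|\chi_a-\tilde\chi_a\|,
\]
and therefore $\chi_a=\tilde\chi_a$ for small $a$.
\end{proof}

\end{document}
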